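# Bounded densities are Jacobians of almost bi-Lipschitz maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every measurable density bounded above and below on a bounded Lipschitz domain is the Jacobian of a homeomorphism that fixes the boundary and lies, together with its inverse, in $W^{1,p}$ for every $p<\infty$. Both maps have modulus of continuity $Ct\log^\beta(1/t)$, where $\beta$ depends only on the dimension. This is optimal up to the value of $\beta$. It follows that every separated net is equivalent to the integer lattice with polylogarithmic distortion, which disproves a conjecture of Dymond and Kaluža.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain. A *density* is a Borel function $f:\Omega\to(0,\infty)$ with $\int_\Omega f=|\Omega|$. We look for a homeomorphism $u$ of $\overline\Omega$ with

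$$Ju:=\det Du=f\ \text{ a.e. in }\Omega,\qquad u=\mathrm{id}\ \text{ on }\partial\Omega. \tag{1.1}$$

For smooth or Hölder continuous data this problem was solved by Moser [Mo] and Dacorogna–Moser [DM]. How regular a solution can be when one only assumes

$$\Lambda^{-1}\le f\le\Lambda \tag{1.2}$$

has been studied since the work of Ye [Y] and Rivière–Ye [RY]. Write $\omega_\beta(t)=t\log^\beta(1/t)$.

### Previous results

**Moduli of continuity.** Under (1.2), Rivière and Ye [RY] constructed Hölder solutions, with an exponent depending on $\Lambda$. They obtained every exponent below $1$ when $f$ is continuous. Burago–Kleiner [BK] and McMullen [McM] showed that bi-Lipschitz solutions need not exist. Dymond and Kaluža [DK] strengthened this. They found $\alpha_0(n)>0$ and a continuous positive density on the cube that is not pushed forward to Lebesgue measure by any homeomorphism which, with its inverse, has modulus of continuity $C\omega_{\alpha_0}$.

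**Sobolev regularity.** On a convex domain, the optimal transport map solves the equation in (1.1), though not the boundary condition. It lies in $W^{1,p}_{\rm loc}$ if $f$ is continuous, or has small oscillation depending on $p$ [C]. Under (1.2) it lies in $W^{1,1+\varepsilon}_{\rm loc}$ [DFS, S], and $\varepsilon$ must tend to $0$ as $\Lambda\to\infty$ [W]. For $p<n$, convex integration gives pointwise $W^{1,p}$ solutions that need not be homeomorphisms [KRW]. In the plane, the *inequality* $Ju\ge f$ is treated in [FK].

For unbounded data, Guerra, Koch and Lindberg [GKL] showed that a generic $f\in L^q$ with $f\ge c>0$ admits no $W^{1,p}$ solution with $p\ge n$ and $p>q$. They asked whether $p=q\ge n$ is possible. Without a sign condition, even local solvability fails generically in $L^q$ [H].

**Separated nets.** A separated net is a uniformly discrete set $\mathcal X\subset\mathbb R^n$ that comes within a fixed distance of every point. Following [DK], call $\mathcal X$ *$\omega$-regular* if there are constants $C,c>0$ and a bijection $F:\mathcal X\to\mathbb Z^n$ such that both $G=F$ and $G=F^{-1}$ satisfy

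$$|G(x)-G(y)|\le CR\,\omega(|x-y|/R)\qquad\text{whenever } |x|,|y|<R,\ \ 0<|x-y|<cR .$$

McMullen [McM, Theorem 5.1] proved that each net is $t^s$-regular for some $s>0$. Dymond and Kaluža constructed nets that are not $\omega_{\alpha_0}$-regular. They conjectured [DK, after Theorem 1.2] that $\omega$-irregular nets exist if and only if $\omega(t)/t^s\to0$ as $t\to 0$ for every $s\in(0,1)$.

### New results

**Theorem A.** *There is $\beta=\beta(n)$ such that, for every density satisfying (1.2), problem (1.1) has a homeomorphic solution with*

$$\|Du\|_{L^p(\Omega)}+\|D(u^{-1})\|_{L^p(\Omega)}\le C(\Omega,\Lambda)\,p^\beta\qquad\text{for all }1\le p<\infty .$$

*Moreover, $|u(E)|=\int_Ef$ for measurable $E\subset\Omega$, and both $u$ and $u^{-1}$ have modulus of continuity $C(\Omega,\Lambda)\,\omega_\beta(t)$ for $t\le 1/2$.*

To my knowledge, neither a $W^{1,n}$ solution nor a Hölder exponent independent of $\Lambda$ was previously known under (1.2).

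**Theorem B.** *Every separated net in $\mathbb R^n$ is $\omega_\beta$-regular, with the same $\beta(n)$.*

Since $\omega_\beta(t)/t^s\to0$ for all $s<1$, the conjecture of [DK] is false. By the examples of [DK], Theorems A and B both fail for small $\beta$. The threshold in both problems is therefore polylogarithmic.

**Theorem C.** *There is $c_0=c_0(n)$ with the following property. If $p>n$ and $f$ is a density with $f,1/f\in L^{c_0p}(\Omega)$, then (1.1) has a homeomorphic solution with $u,u^{-1}\in W^{1,p}$.*

We do not determine the best $\beta$. Theorem C answers the question of [GKL] only up to the factor $c_0$ in the exponent.

### Method

Our construction resembles an idea of Policastro [P]. To estimate how far a map is from preserving volume, he factors it into a measure-preserving map and a map that carries the Jacobian. He then controls the second factor through a linear divergence equation. He also shows that the determinant of an ill-conditioned matrix can be changed cheaply, by altering only its least stretched direction.

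Our building blocks have a similar factorisation, of the form $V\circ\Theta^{-1}$. Here $\Theta$ is an ill-conditioned, almost volume-preserving shear, and $V(y)=y+w(y)e_n$ moves points in one direction only. The Jacobian equation for $V$ is exactly linear, since $JV=1+\partial_nw$. For a rough right-hand side it normally has no regular solution. We choose $\Theta$, depending on $f$, so that it almost does.

The main step is Proposition 2.3. It reduces an $L^1$ error by a fixed factor at the price of one shear. Under composition the sizes of these shears add rather than multiply, so an error $e^{-k}$ costs only a power of $k$. A Newton iteration then gives an exact solution.

**Notation.** Constants $C$, including those in exponents and in $O(\cdot)$, depend only on $n$ unless indicated, and may change from line to line. We write $\langle h\rangle_E$ for the average of $h$ over $E$, and $y=(y',y_n)$. The gradient in the *horizontal* variables $y'$ is $\nabla'$. Matrices carry the operator norm. Cubes have sides parallel to the axes, and $\lambda Q$ is the concentric dilate of a box $Q$.

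## 2. Straightening a bounded function by shears

A *$(\gamma,K)$-shear* is a map $\theta(y)=(y'+X(y),y_n)$, where $X:\mathbb R^n\to\mathbb R^{n-1}$ is Lipschitz, $|\nabla'X|\le\gamma$ and $|\partial_nX|\le K$.

For $\gamma\le1/4$, such a map is the identity plus a contraction on each horizontal hyperplane. It is therefore a $C(1+K)$-bi-Lipschitz bijection of $\mathbb R^n$. Its Jacobian is $1+O(\gamma)$ and its inverse is a $(2\gamma,2K)$-shear. Multiplying block triangular matrices shows that, if $k\gamma\le1/4$,

$$\text{a composition of $k$ $(\gamma,K)$-shears is a $(2k\gamma,2kK)$-shear.}\tag{2.1}$$

In this section $\gamma$ is the reciprocal of an integer that is large in terms of $n$. We are given a Borel function $g:\mathbb R^n\to[-1,1]$, a Lipschitz function $w$, a number $\delta\in[0,1]$ and a compactly supported integrable $b\ge0$ such that

$$|\nabla w-ge_n|\le\delta+b\quad\text{a.e.}\tag{2.2}$$

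Let $U$ be the union of all open cubes $Q$ with $\langle b\rangle_Q>\gamma^{n+2}$. Then $b\le\gamma^{n+2}$ a.e. outside $U$. The maximal inequality and the definition of $U$ give

$$|U|\le C\gamma^{-n-2}\|b\|_1,\qquad \operatorname{dist}(y,\operatorname{supp}b)\le C(\gamma^{-n-2}\|b\|_1)^{1/n}\quad(y\in U).\tag{2.3}$$

Put $d(y)=\operatorname{dist}(y,\mathbb R^n\setminus U)$ and $r=\gamma d$, and define

$$G(y,\rho)=2^{1-n}\int_{[-1,1]^{n-1}}g(y'+\rho\tau,y_n)\,d\tau,\qquad H(y)=G(y,r(y)).$$

Thus $H=g$ outside $U$. For each fixed $y_n$, the function $G$ is locally Lipschitz in $(y',\rho)$ for $\rho>0$, and

$$|\nabla'G|+|\partial_\rho G|\le C/\rho,\qquad |\nabla'H|\le C/r\ \text{ in }U.\tag{2.4}$$

**Lemma 2.1 (averaging).** *There is a Lipschitz function $\bar w$, equal to $w$ outside $U$, with $|\nabla\bar w-He_n|\le\delta+C\gamma$ a.e.*

*Proof.* For $\rho>0$ let $R=R(y,\rho)=(y'+[-\rho,\rho]^{n-1})\times[y_n,y_n+\gamma\rho]$, and set

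$$I(y,\rho)=\int_0^1\!\!\int_{y_n}^{y_n+s\gamma\rho}G((y',t),\rho)\,dt\,ds,\qquad W(y,\rho)=\langle w\rangle_R-I(y,\rho).$$

Define $\bar w(y)=W(y,r(y))$ in $U$ and $\bar w=w$ elsewhere.

Suppose first that $g$ and $w$ are smooth. Then $\partial_nI=\langle g\rangle_R-G$, and $|\nabla'I|+|\partial_\rho I|\le C\gamma$ by (2.4). Hence

$$\nabla_yW-Ge_n=\langle\nabla w-ge_n\rangle_R+O(\gamma),\qquad|\partial_\rho W|\le C(1+\langle b\rangle_R).$$

Since $|\nabla r|\le\gamma$, it follows that

$$|\nabla\bar w-He_n|\le\delta+C\gamma+C\langle b\rangle_{R(y,r(y))}\quad\text{a.e. in }U.\tag{2.5}$$

For general data, mollify $g,w,b$, which preserves (2.2), and keep $U$ and $r$ fixed. The corresponding functions $\bar w$ and $\langle b\rangle_R$ converge locally uniformly in $U$. The functions $H$ converge in $L^1_{\rm loc}$, because the maps $y\mapsto(y'+r(y)\tau,y_n)$ are uniformly bi-Lipschitz. So (2.5) holds in general.

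For $y\in U$, the open cube with centre $y$ and side $4d(y)$ contains a point outside $U$. The average of $b$ over it is therefore at most $\gamma^{n+2}$. This cube contains $R(y,r(y))$, whose volume is $2^{n-1}\gamma^{n+1}d(y)^n$. Hence $\langle b\rangle_R\le C\gamma$, which proves the estimate in $U$.

Finally, $|\bar w-w|\le C(1+\operatorname{Lip}w)\,r$. So $\bar w-w$ is continuous, vanishes outside $U$, and has bounded gradient in $U$. It is therefore Lipschitz, with zero gradient a.e. outside $U$. There the estimate follows from (2.2). ∎

The next lemma solves $\partial_nz=h$ approximately, after a slight tilt, when $h$ has small local averages. The splitting of frequencies is the one used in velocity averaging [GLPS].

**Lemma 2.2 (tilting).** *Let $1/\varepsilon$ be a large integer, let $Q_0=(0,1)^n$, and let $h:Q_0\to[-2,2]$ be Borel. Let $\bar h$ be obtained by averaging $h$ over each cube of the grid of side $\varepsilon^6$. There are $X\in C_c^\infty(Q_0,\mathbb R^{n-1})$ and $z\in C_c^\infty(Q_0)$ such that, with $\theta(x)=(x'+X(x),x_n)$,*

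$$|X|+|\nabla X|\le C\varepsilon,\qquad\|\nabla z\|_1\le C\varepsilon^{-4},\qquad\|\partial_nz-h\circ\theta\|_{L^1(Q_0)}\le C\varepsilon+\|\bar h\|_1 .$$

*Proof.* Extend $h$ and $\bar h$ periodically, and let $c_m$, $m\in\mathbb Z^n$, be the Fourier coefficients of $h_0=h-\bar h$. Poincaré's inequality on the small cubes gives $|\int h_0\psi|\le C\varepsilon^6\|\nabla\psi\|_2$ for smooth periodic $\psi$. Thus

$$c_0=0,\qquad\sum|c_m|^2\le4,\qquad\sum_{m\ne0}|c_m|^2/|m|^2\le C\varepsilon^{12}.$$

Choose $\tau$ uniformly at random in $[-\varepsilon^2,\varepsilon^2]^{n-1}$ and put $e=(\tau,1)$. Call $m\neq0$ *resonant* if $|m\cdot e|\le\varepsilon^4|m|$. This is impossible if $|m'|\le|m|/2$. Otherwise $|m_i|\ge|m|/(2\sqrt n)$ for some $i<n$. Given the other coordinates of $\tau$, resonance then confines $\tau_i$ to an interval of length $C\varepsilon^4$. So each $m$ is resonant with probability at most $C\varepsilon^2$, and we may fix $\tau$ with $\sum_{m\text{ resonant}}|c_m|^2\le C\varepsilon^2$.

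Let
$$Z(x)=\sum_m \frac{c_m\exp(2\pi i\,m\cdot x)}{2\pi i\,m\cdot e},$$
where the sum runs over a sufficiently large finite symmetric set of nonresonant $m\ne0$. Then $Z$ is real, smooth and periodic, and

$$\|e\cdot\nabla Z-h_0\|_2\le C\varepsilon,\qquad\|\nabla Z\|_2\le C\varepsilon^{-4},\qquad\|Z\|_2\le C\varepsilon^2 .$$

Take $\chi\in C_c^\infty(Q_0,[0,1])$ with $|\nabla\chi|\le C/\varepsilon$ and $|Q_0\cap\{\chi\ne1\}|\le C\varepsilon$. Put

$$\Sigma(x)=(x'+x_n\tau,x_n),\qquad X=\chi x_n\tau,\qquad z=\chi\cdot(Z\circ\Sigma).$$

Composition with $\Sigma$ preserves the $L^p(Q_0)$ norms of periodic functions. The first two estimates follow. For the third, note that
$$\partial_nz=\chi\,(e\cdot\nabla Z)\circ\Sigma+(\partial_n\chi)\,Z\circ\Sigma,$$
so $\|\partial_nz-\chi\,h\circ\Sigma\|_1\le C\varepsilon+\|\bar h\|_1$. The functions $\chi\,h\circ\Sigma$ and $h\circ\theta$ are bounded by $2$ and agree where $\chi=1$. ∎

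**Proposition 2.3.** *Assume (2.2). There are a $(C\gamma,\gamma^{-C})$-shear $\theta$, a Lipschitz function $w^*$ and a function $b^*\ge0$ such that*

$$|\nabla w^*-(g\circ\theta)e_n|\le\delta+C\gamma+b^*\ \text{ a.e.},\qquad\|b^*\|_1\le e^{-1}\|b\|_1 .$$

*Outside $U$ we have $\theta=\mathrm{id}$, $w^*=w$ and $b^*=0$.*

*Proof.* Put $\varepsilon=\gamma^{n+3}$. Take a Whitney decomposition of $U$ into cubes $Q$, of side $\ell=\ell(Q)$, such that $\ell\le d\le C\ell$ on $3Q$ and the cubes $3Q$ have bounded overlap. Keep finitely many of them, covering all of $U$ except a set of measure at most $\varepsilon|U|$.

We subdivide each retained cube in two ways.

* Cut $Q$ by horizontal hyperplanes into *plates* $P$ of height $\varepsilon^5\ell$. Divide every edge of each plate into $\varepsilon^{-6}$ equal parts, obtaining *boxes* $B$ of height $\varepsilon^{11}\ell$.
* Cut $Q$ by horizontal hyperplanes into *sheets* $S$ of height $\varepsilon^{13}\ell$.

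*Step 1: a random shear makes $g$ weakly close to $H$.* For each sheet choose a Lipschitz function $\chi_S$, equal to $1$ on $S$ and $0$ outside $3S$, with $|\nabla'\chi_S|\le C/\ell$ and $|\partial_n\chi_S|\le C\varepsilon^{-13}/\ell$. The sets $3S$ have bounded overlap.

Let $\Pi:\mathbb R\to[-1,1]$ be a $1$-periodic triangle wave with slopes $\pm4$, applied to vectors coordinatewise. Let the $\xi_S$ be independent and uniform in $[0,1]^{n-1}$. Define

$$\theta_1(y)=\Big(y'+r(y)\,\Pi\Big(\sum_S\chi_S(y)\xi_S\Big),\ y_n\Big),\qquad h=g\circ\theta_1-H .$$

We have $|\nabla r|\le\gamma$, and $r\le C\gamma\ell$ on $3Q$. So $\theta_1$ is always a $(C\gamma,C\varepsilon^{-13})$-shear. Also $|h|\le2$, and outside $U$ we have $\theta_1=\mathrm{id}$ and $h=0$.

Let $y\in S$, and condition on all the variables other than $\xi_S$. Since $\chi_S(y)=1$, the vector $\Pi(\cdots)$ is uniform in $[-1,1]^{n-1}$. So $h(y)$ has conditional mean zero. If $\tilde y\notin3S$, then $h(\tilde y)$ does not depend on $\xi_S$, and therefore $\mathbb E[h(y)h(\tilde y)]=0$.

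For a box $B$ and a sheet $S$ in the same cube, $|B\cap3S|\le3\varepsilon^2|B|$. Hence $\mathbb E\big[\langle h\rangle_B^2\big]\le12\varepsilon^2$. We may therefore fix the $\xi_S$ so that

$$\sum_B\Big|\int_Bh\Big|\le4\varepsilon|U|.\tag{2.6}$$

*Step 2: tilting inside the plates.* Write each plate as $L_P(Q_0)$, where $L_P(x)=y_P+(\ell x',\varepsilon^5\ell x_n)$. Lemma 2.2, applied to $h\circ L_P$, gives $\theta_P$ and $z_P$. On $P$ put

$$\theta_2=L_P\circ\theta_P\circ L_P^{-1},\qquad z=\varepsilon^5\ell\;z_P\circ L_P^{-1}.$$

Outside the plates put $\theta_2=\mathrm{id}$ and $z=0$. On $P$ we have $\partial_nz=(\partial_nz_P)\circ L_P^{-1}$ and $\nabla'z=\varepsilon^5(\nabla'z_P)\circ L_P^{-1}$.

Let $b^*=|\nabla z-(h\circ\theta_2)e_n|$. Sum the estimates of Lemma 2.2 over the plates, use (2.6), and add the contribution of the uncovered part of $U$. With (2.3), this gives

$$\|b^*\|_1\le C\varepsilon|U|\le C\gamma\|b\|_1\le e^{-1}\|b\|_1 .$$

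The map $\theta_2$ is a $(C\varepsilon,C\varepsilon^{-4})$-shear. It preserves each plate and moves its points horizontally by at most $C\varepsilon\ell$. Since $r\ge\gamma\ell$ on the plate, (2.4) gives $|H\circ\theta_2-H|\le C\varepsilon/\gamma\le C\gamma$.

Set $\theta=\theta_1\circ\theta_2$ and $w^*=\bar w+z$, with $\bar w$ from Lemma 2.1. The required inequality follows from $g\circ\theta=H\circ\theta_2+h\circ\theta_2$. ∎

## 3. Exponentially small errors at polynomial cost

**Proposition 3.1.** *Let $A$ be large in terms of $n$, and let $0<\sigma\le1$. Let $\phi:\mathbb R^n\to[1/A,A]$ be Borel, equal to $1$ outside a set $F$ of diameter at most $1$, with $\|\phi-1\|_1\le\sigma^n$. There is an $A^C$-bi-Lipschitz bijection $v$ of $\mathbb R^n$ such that:*

1. *$v$ fixes $\{y_n=0\}$ pointwise and preserves both half-spaces;*
2. *$|v-\mathrm{id}|\le A^C\sigma$, and the set $\{v\ne\mathrm{id}\}$ has measure at most $A^C\sigma$ and lies within distance $A^C\sigma$ of $F$;*
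3. *$|\phi/Jv-1|\le CA^{-2}$ outside a set of measure at most $e^{-A^3}$.*

*Proof.* Put $k=\lceil A^4\rceil$ and $\gamma=k^{-2}$. Inequality (2.2) holds with

$$g_0=(\phi-1)/A,\qquad w_0=0,\qquad\delta_0=0,\qquad b_0=|g_0|.$$

Apply Proposition 2.3 $k$ times. We obtain shears $\theta_j$ and data $g_{j+1}=g_j\circ\theta_j$, $w_{j+1}$, $\delta_{j+1}$, $b_{j+1}$. They satisfy $\|b_j\|_1\le e^{-j}\sigma^n$ and $\delta_j\le Cj\gamma\le C/k\le1$.

Let $U_0,\dots,U_k$ be the associated open sets and $\mathcal U$ their union. By (2.3), $|U_j|\le A^Ce^{-j}\sigma^n$. Since $b_{j+1}$ vanishes outside $U_j$, (2.3) also shows that $\mathcal U$ lies within distance $A^C\sigma$ of $F$. By (2.1), the map $\Theta=\theta_0\circ\dots\circ\theta_{k-1}$ is a $(C/k,A^C)$-shear.

Apply Lemma 2.1 to the last data. We obtain $\bar w$ and $H$ with

$$|\nabla\bar w-He_n|\le C/k,\qquad H=g_0\circ\Theta\ \text{ outside }U_k .$$

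Since $H$ is an average of values of $g_0$, we have $1/A\le1+AH\le A$. Define $V(y)=y+A\bar w(y)e_n$. Then

$$JV=1+A\partial_n\bar w=(1+AH)(1+O(A^{-2})).$$

In particular $V$ increases along vertical lines with slope at least $1/(2A)$. It is therefore an $A^C$-bi-Lipschitz bijection.

Let $v_0=V\circ\Theta^{-1}$. As $J\Theta=1+O(1/k)$, we have $Jv_0=\phi\,(1+O(A^{-2}))$ a.e. outside $\Theta(U_k)$. That set has measure at most $A^Ce^{-k}\le e^{-A^3}$. Moreover $v_0=\mathrm{id}$ outside $\mathcal U$. Every point is thus within $C|\mathcal U|^{1/n}$ of a fixed point of $v_0$, so $|v_0-\mathrm{id}|\le s:=A^C\sigma$.

It remains to arrange (1). On each horizontal hyperplane, $\bar w$ and $\Theta^{-1}-\mathrm{id}$ are $(C/k)$-Lipschitz. Hence $\zeta(y')=v_0(y',0)-(y',0)$ is $CA^{-3}$-Lipschitz. Define

$$\Xi(y)=y+\Big(1-\frac{|y_n|}{A^3s}\Big)_+\zeta(y').$$

Then $|D\Xi-I|\le CA^{-3}$, $|\Xi-\mathrm{id}|\le s$, and $\Xi=v_0$ on $\{y_n=0\}$. Also $\Xi(y)=y$ unless $(y',0)\in\mathcal U$ and $|y_n|<A^3s$. So $v=\Xi^{-1}\circ v_0$ satisfies (2) and (3). It fixes the hyperplane and is the identity far away, so it preserves each half-space. ∎

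Let $\mathcal G$ be the group of bi-Lipschitz homeomorphisms of $\mathbb R^n$ that equal the identity outside $\Omega$.

**Proposition 3.2.** *There are $c_1=c_1(n)\ge1$ and $A_0=A_0(\Omega)$ with the following property. Let $A\ge A_0$ and $0<\sigma\le A^{-c_1}$. Let $\phi:\Omega\to[1/A,A]$ be Borel with $\|\phi-1\|_1\le\sigma^n$. Then there is an $A^{c_1}$-bi-Lipschitz $v\in\mathcal G$ with*

$$|\{v\ne\mathrm{id}\}|\le A^{c_1}\sigma,\qquad|\{x\in\Omega:|\phi/Jv-1|>1/A\}|\le e^{-A}.$$

*Proof.* Fix a cubical grid so fine that, for each grid cube $Q$ meeting $\Omega$, there is a bi-Lipschitz bijection $\Gamma_Q$ of $\mathbb R^n$ with

$$J\Gamma_Q=1,\qquad\operatorname{diam}\Gamma_Q(2Q)\le1,\qquad\Gamma_Q(\Omega\cap2Q)=\Gamma_Q(2Q)\cap\{y_n>0\}.$$

Here $2Q$ is taken open. Near the boundary, $\Gamma_Q$ is a rotation followed by a map $(x',x_n)\mapsto(x',x_n-\psi(x'))$ with $\psi$ Lipschitz. In the interior it is a translation.

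Take $A_0$ larger than the number of these cubes, the reciprocal of their side, and the bi-Lipschitz constants of the $\Gamma_Q$. All these quantities are then absorbed into powers of $A$ whose exponents depend only on $n$.

Colour the cubes with $2^n$ colours according to the parities of their coordinates. Cubes of one colour have disjoint doubles. Let $\phi_Q=\phi$ on $Q\cap\Omega$ and $\phi_Q=1$ elsewhere. Let $\phi_j$ be the product of the $\phi_Q$ of colour $j$.

Starting with $W_0=\mathrm{id}$, we construct $W_j\in\mathcal G$ for $j\le2^n$. Each will be $A^C$-bi-Lipschitz, with $|W_j-\mathrm{id}|\le A^C\sigma$ and $|\{W_j\ne\mathrm{id}\}|\le A^C\sigma$. The exponents will not depend on $c_1$, which is chosen last.

For $Q$ of colour $j$, apply Proposition 3.1 to $\phi_Q\circ W_{j-1}^{-1}\circ\Gamma_Q^{-1}$, with $F=\Gamma_Q(W_{j-1}(Q))$ and with $A^C\sigma$ in place of $\sigma$. If $c_1$ is large, then $W_{j-1}(Q)\subset\frac32Q$, and the resulting map is the identity outside a compact subset of $\Gamma_Q(2Q)$. Replace this map by the identity on the lower half-space, and conjugate it back by $\Gamma_Q$. We obtain an element of $\mathcal G$ supported in $2Q$.

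The maps of colour $j$ have disjoint supports, so they combine into one $A^C$-bi-Lipschitz map $v_j$. Put $W_j=v_j\circ W_{j-1}$. It has the required properties. Moreover,

$$(Jv_j)\circ W_{j-1}=\phi_j\,(1+O(A^{-2}))$$

in $\Omega$, outside a set of measure at most $A^Ce^{-A^3}$. By the chain rule, $v=W_{2^n}$ satisfies the conclusion when $c_1$ and $A_0$ are large. ∎

## 4. The iteration

We use two standard facts about bounded Lipschitz domains.

**(F1) Divergence equation.** If $h\in L^\infty(\Omega)$ has mean zero, there is a vector field $\psi\in\bigcap_{p<\infty}W_0^{1,p}(\Omega)$ with $\operatorname{div}\psi=h$ and $\|D\psi\|_p\le C_\Omega\,p\,\|h\|_\infty$ for all $p\ge2$.

This is Bogovskiĭ's solution [G, §III.3]. We recall why the constant is linear in $p$. One splits $h$ into finitely many bounded mean-zero pieces, supported in subdomains that are star-shaped with respect to balls. On each subdomain, $h\mapsto D\psi$ is an $L^2$-bounded singular integral whose kernel satisfies $|\nabla_xK(x,y)|\le C_\Omega|x-y|^{-n-1}$. It therefore maps $L^\infty$ to BMO, and the John–Nirenberg inequality gives the bound.

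**(F2) Lipschitz truncation** [AF, DMS]. Let $\psi\in W_0^{1,2}(\Omega)$ be extended by zero, and let $\lambda>0$. There is a $C_\Omega\lambda$-Lipschitz map that vanishes outside $\Omega$ and equals $\psi$ a.e. on $\{\mathcal M(D\psi)\le\lambda\}$. Here $\mathcal M$ is the Hardy–Littlewood maximal operator.

For a density $f$ and $u\in\mathcal G$, define

$$u_\#f=(f/Ju)\circ u^{-1},\qquad E_\delta(f,u)=\int_\Omega\big(|f-Ju|-\delta Ju\big)_+,\qquad\Delta_f(T)=\int_\Omega\operatorname{dist}\big(f,[1/T,T]\big).$$

Then $u_\#f$ is a density, and a change of variables gives

$$E_\delta(f,v\circ u)=E_\delta(u_\#f,v).\tag{4.1}$$

For an invertible matrix $L$ put $\kappa(L)=\max(|L|,|L^{-1}|)$. This quantity is submultiplicative.

**Lemma 4.1 (Newton step).** *Let $\rho$ be a density and let $\delta>0$ be small in terms of $\Omega$. There is $\nu\in\mathcal G$ with $|D\nu-I|\le\delta^{2/3}$ and*

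$$E_{\delta^{4/3}}(\rho,\nu)\le2E_\delta(\rho,\mathrm{id})+\exp(-\delta^{-1/5}).$$

*Proof.* Let $h_0$ be the truncation of $\rho-1$ to $[-\delta,\delta]$, and let $h=h_0-\langle h_0\rangle_\Omega$. Then $|h|\le2\delta$. Since $\rho-1$ has mean zero, $\|\rho-1-h\|_1\le2E_\delta(\rho,\mathrm{id})$.

Take $\psi$ from (F1), and let $\tilde\psi$ be its truncation from (F2) at level $\lambda=\delta^{3/4}$. For small $\delta$, the map $\nu=\mathrm{id}+\tilde\psi$ lies in $\mathcal G$ and satisfies $|D\nu-I|\le C_\Omega\lambda\le\delta^{2/3}$.

The maximal operator is bounded on $L^p$ uniformly for $p\ge2$. Hence

$$|\{\mathcal M(D\psi)>\lambda\}|\le(C_\Omega\,p\,\delta^{1/4})^p\le\exp(-\delta^{-1/5}),$$

where we chose $p=\delta^{-1/4}/(eC_\Omega)$. Almost everywhere outside this set, $D\tilde\psi=D\psi$, and so
$$|J\nu-1-h|\le C_\Omega\delta^{3/2}\le\delta^{4/3}J\nu .$$
On the set itself, $|J\nu-1-h|\le1$. The claim follows. ∎

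From now on, $a=2nc_1+2$. This number depends only on $n$.

**Proposition 4.2.** *There is $T_*=T_*(\Omega)\ge4$ with the following property. Let $T\ge T_*$, let $f$ be a density, and let $u\in\mathcal G$ satisfy $1/T\le Ju\le T$ and $E_{1/T}(f,u)\le\mu$, where $0<\mu\le T^{-a}$. Then there is $v\in\mathcal G$ such that:*

1. *$T^{-a}\le J(v\circ u)\le T^a$;*
2. *$E_{T^{-a}}(f,v\circ u)\le C\Delta_f(T)+\exp(-T^{1/6})$;*
3. *$\kappa(Dv)\le T^a$ a.e., and $\kappa(Dv)\le1+T^{-1/2}$ outside a set of measure at most $T^a\mu^{1/n}$.*

*Proof.* Put $\rho=u_\#f$ and $A=T^2$. Let $\bar\rho$ and $\rho^0$ be the truncations of $\rho$ to $[1/A,A]$ and to $[1-1/T,1+1/T]$ respectively. The function $\phi=\bar\rho/\rho^0$ takes values in $[1/A,A]$, and
$$\|\phi-1\|_1\le2\|\rho-\rho^0\|_1\le2\mu .$$
Since $\sigma=(2\mu)^{1/n}\le A^{-c_1}$, Proposition 3.2 applies to $\phi$ and gives a map $v_0$.

Outside a set of measure at most $e^{-A}$ we have $|\bar\rho/Jv_0-1|\le2/T$. On that set, $|\bar\rho-Jv_0|\le A^{nc_1}$. Also

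$$\|\rho-\bar\rho\|_1=\int_\Omega\operatorname{dist}\big(f,[Ju/A,\,A\,Ju]\big)\le\Delta_f(T).$$

Therefore $E_{2/T}(\rho,v_0)\le\Delta_f(T)+A^{nc_1}e^{-A}$.

Choose an integer $s=s(n)$ with $(4/3)^s\ge2a$. Using (4.1), apply Lemma 4.1 $s$ times, with $\delta_i=(2/T)^{(4/3)^i}$ for $0\le i<s$. Let $\nu$ be the composition of the resulting maps and put $v=\nu\circ v_0$. Since $(2/T)^{(4/3)^s}\le T^{-a}$,

$$E_{T^{-a}}(f,v\circ u)\le2^s\Big(\Delta_f(T)+A^{nc_1}e^{-A}+\exp\big(-(T/2)^{1/5}\big)\Big).$$

This gives (2) for large $T$. For large $T$ we also have $\kappa(D\nu)\le1+T^{-1/2}$ and $1/2\le J\nu\le2$. The map $v_0$ is $T^{2c_1}$-bi-Lipschitz, and is the identity outside a set of measure at most $T^{2c_1}(2\mu)^{1/n}$. These facts give (1) and (3). ∎

Now suppose that a density $f$, a map $u_0\in\mathcal G$ and a number $T_0\ge T_*$ satisfy

$$1/T_0\le Ju_0\le T_0,\qquad E_{1/T_0}(f,u_0)\le T_0^{-a},\qquad\Delta_f(T)\le T^{-a^2-1}\ \text{ for all }T\ge T_0.\tag{4.2}$$

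With the constant $C$ of Proposition 4.2(2), put

$$T_{m+1}=T_m^a,\qquad\mu_0=T_0^{-a},\qquad\mu_{m+1}=C\Delta_f(T_m)+\exp(-T_m^{1/6}).$$

After enlarging $T_*$ once and for all, (4.2) implies $\mu_m\le T_m^{-a}$ for every $m$. Proposition 4.2 can therefore be iterated. It gives maps $u_{m+1}=v_m\circ u_m\in\mathcal G$ with

$$1/T_m\le Ju_m\le T_m,\qquad E_{1/T_m}(f,u_m)\le\mu_m,\qquad\kappa(Du_m)\le\kappa_0T_1\cdots T_m\le\kappa_0T_m^2,\tag{4.3}$$

where $\kappa_0=\|\kappa(Du_0)\|_\infty$.

**Lemma 4.3.** *Assume (4.2), and let $\mathcal K=\sup_m\kappa(Du_m)$. For $p\ge1$,*

$$\|\mathcal K\|_{L^p(\Omega)}\le C_\Omega\,\kappa_0\Big(T_0^{4a}+\sum_{m\ge0}T_m^{4a^2}\mu_{m+1}^{1/(np)}\Big).\tag{4.4}$$

*If $\mathcal K\in L^{p_0+n}(\Omega)$ for some $p_0>n$, then (1.1) has a homeomorphic solution $u$ such that, for all $p>1$,*

$$\int_\Omega|Du|^p\le\int_\Omega\mathcal K^p,\qquad\int_\Omega|D(u^{-1})|^p\le\int_\Omega\mathcal K^{p+n}.\tag{4.5}$$

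*Proof.* Let $G_m=u_m^{-1}\{\kappa(Dv_m)>1+T_m^{-1/2}\}$. Then $|G_m|\le T_m^{a+1}\mu_m^{1/n}$. Note that $\prod_j(1+T_j^{-1/2})\le C$. So if $m$ is the last index with $x\in G_m$, the chain rule and (4.3) give $\mathcal K(x)\le C\kappa_0T_{m+1}^2$. Thus

$$\mathcal K\le C\kappa_0\Big(1+\sum_mT_{m+1}^2\mathbf 1_{G_m}\Big)\quad\text{a.e.}$$

The $m$-th summand has $L^p$ norm at most $T_m^{4a}\mu_m^{1/(np)}$. This proves (4.4).

Each $u_m$ satisfies (4.5), the second inequality by a change of variables. If $\mathcal K\in L^{p_0+n}$, then $u_m$ and $u_m^{-1}$ are bounded in $W^{1,p_0}(\Omega)$. Along a subsequence they converge uniformly, and weakly in $W^{1,p_0}$, to mutually inverse homeomorphisms $u$ and $u^{-1}$ that equal the identity outside $\Omega$. Lower semicontinuity gives (4.5).

By (4.3), $\|f-Ju_m\|_1\le\mu_m+|\Omega|/T_m\to0$. The Jacobian is weakly continuous in $W^{1,p_0}$ for $p_0>n$, so $Ju=f$. ∎

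## 5. Proofs of the theorems

### Proof of Theorem A

Call a density *admissible* if it satisfies (4.2) with $u_0=\mathrm{id}$ and $T_0=T_*$.

*Step 1: admissible densities.* Suppose that $f$ is admissible and $1/M\le f\le M$. Then $\mu_{m+1}=\exp(-T_m^{1/6})$ whenever $T_m\ge M$. Put $\beta=6(4a^2+1)$. Since $e^{-x}\le Cx^{-\beta}$ for $x>0$, for such $m$ we have

$$T_m^{4a^2}\mu_{m+1}^{1/(np)}\le Cp^\beta\,T_m^{-1}.$$

The other terms in (4.4) sum to at most $C(\Omega,M)$. Hence $\|\mathcal K\|_p\le C(\Omega,M)p^\beta$ for all $p\ge1$. Lemma 4.3 gives a solution with

$$\|Du\|_p+\|D(u^{-1})\|_p\le C(\Omega,M)\,p^\beta .$$

For the inverse we used that $(p+n)^{\beta(1+n/p)}\le Cp^\beta$. The case $p=1$ follows from Hölder's inequality.

*Step 2: reduction to an admissible density.* Let $f$ satisfy (1.2). Put $N=\lceil2T_*\Lambda^2\rceil$ and $f_j=1+(j/N)(f-1)$ for $0\le j\le N$. These densities satisfy (1.2), and $|f_{j+1}/f_j-1|\le1/(2T_*)$.

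We claim that for each $j$ there is $\Phi_j\in\mathcal G$, with bi-Lipschitz constant at most $C(\Omega,\Lambda)$, such that $(\Phi_j)_\#f_j$ is admissible. For $j=0$ take the identity.

Suppose that $\Phi_j$ has been found. Then $\rho=(\Phi_j)_\#f_j$ takes values in $[1/M,M]$ for some $M=M(\Omega,\Lambda)$. Run the iteration for $\rho$, obtaining maps $u_m$. Choose $m\ge1$, depending only on $\Omega$ and $M$, so large that

$$T_{m-1}\ge M,\qquad T_m\ge4T_*,\qquad2\mu_m=2\exp(-T_{m-1}^{1/6})\le(2MT_m)^{-a^2-1}.$$

Set $\Phi_{j+1}=u_m\circ\Phi_j$. Its bi-Lipschitz constant is controlled by (4.3).

The density $\tilde\rho=(\Phi_{j+1})_\#f_{j+1}$ equals $\eta\rho_m$, where $\rho_m=(u_m)_\#\rho$ and $|\eta-1|\le1/(2T_*)$. Therefore

$$|\tilde\rho-1|\le2\big(|\rho_m-1|-1/T_m\big)_++1/T_* ,$$

and so $E_{1/T_*}(\tilde\rho,\mathrm{id})\le2\mu_m\le T_*^{-a}$. It follows also that $\Delta_{\tilde\rho}(T)\le2\mu_m$ for all $T\ge T_*$. By (4.3), $\Delta_{\tilde\rho}(T)=0$ for $T\ge2MT_m$. The choice of $m$ now shows that $\tilde\rho$ is admissible, which proves the claim.

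Apply Step 1 to $(\Phi_N)_\#f$, obtaining $\tilde u$. Then $u=\tilde u\circ\Phi_N$ solves (1.1) with the stated $L^p$ bounds.

*Step 3: the remaining assertions.* The identity $|u(E)|=\int_Ef$ is the area formula for $W^{1,p}$ homeomorphisms with $p>n$. For $p\ge2n$ and $x,y$ in a ball $B$, Morrey's inequality gives

$$|u(x)-u(y)|\le C|x-y|^{1-n/p}\|Du\|_{L^p(B)},\tag{5.1}$$

with $C$ independent of $p$. Take $B\supset\overline\Omega$ and $p=2n+\log(1/|x-y|)$. This gives the modulus of continuity of $u$, and the same argument applies to $u^{-1}$. ∎

### Proof of Theorem C

Put $c_0=9na^2$ and $q=c_0p$. Since $f,1/f\in L^q$, we have $\Delta_f(T)\le C_fT^{1-q}$. So the last condition in (4.2) holds for large $T_0$.

For large $T_0$ there is also a density $\tilde f$ with

$$\tilde f-1\in C_c^\infty(\Omega),\qquad1/T_0\le\tilde f\le T_0,\qquad\|f-\tilde f\|_1\le T_0^{-a}.$$

To obtain it, truncate $f$ to $[2/T_0,T_0/2]$, replace it by $1$ near $\partial\Omega$, and mollify. The total $L^1$ error can be made at most $C_fT_0^{1-q}$. Then restore the mean by adding a correspondingly small multiple of a fixed bump function.

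Moser's theorem [Mo], in its compactly supported form, gives $u_0\in\mathcal G$ with $Ju_0=\tilde f$. Thus (4.2) holds.

Now $\mu_{m+1}\le C_{f,q}T_m^{1-q}$ and $(q-1)/(2np)>4a^2$. By (4.4), $\mathcal K\in L^{2p}(\Omega)\subset L^{p+n}(\Omega)$. Lemma 4.3 completes the proof. ∎

### Proof of Theorem B

We pass from densities to nets by the matching argument of McMullen [McM]. In this proof, constants may depend on the net $\mathcal X$.

Let $V_x$, $x\in\mathcal X$, be the closed Voronoi cells. Their diameters are bounded above and their volumes are bounded below. So the function $f=1/|V_x|$ on $V_x$ satisfies $\Lambda^{-1}\le f\le\Lambda$ for some $\Lambda$.

Let $B_R$ denote the open ball of radius $R$ about the origin. Put $\Omega_0=B_1$ and $\Omega_j=B_{2^j}\setminus\overline{B_{2^{j-1}}}$ for $j\ge1$. Let $\bar f=\langle f\rangle_{\Omega_j}$ on $\Omega_j$.

Define $\varrho(t)$ by $|B_{\varrho(t)}|=\int_{B_t}\bar f$. Both $\varrho(t)/t$ and $\varrho'(t)$ are bounded above and below by positive constants. So the radial map $\Phi(x)=\varrho(|x|)x/|x|$ is bi-Lipschitz, and its Jacobian is $\bar f$.

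Apply Theorem A to $f/\bar f$ on each $\Omega_j$. Up to scaling there are only two such domains, so the constants are uniform. The solutions glue to a homeomorphism $u$ of $\mathbb R^n$ with

$$\|Du\|_{L^p(B_R)}+\|D(u^{-1})\|_{L^p(B_R)}\le Cp^\beta R^{n/p}\qquad(R\ge1).$$

The homeomorphism $\Psi=\Phi\circ u$ satisfies $|\Psi(E)|=\int_Ef$. Apply (5.1) with $p=2n+\log^+(R/t)$. For $R\ge1$, $x,y\in B_R$ and $|x-y|\le t$, we obtain

$$|\Psi^{\pm1}(x)-\Psi^{\pm1}(y)|\le Ct\,\big(1+\log^+(R/t)\big)^\beta.\tag{5.2}$$

The compact sets $\Psi(V_x)$ have volume $1$, overlap only in null sets, and form a locally finite cover of $\mathbb R^n$. Join $x\in\mathcal X$ to $z\in\mathbb Z^n$ when $\Psi(V_x)$ meets $z+[0,1]^n$. This bipartite graph is locally finite. Comparing volumes shows that it satisfies Hall's condition on both sides. By Hall's theorem and the Schröder–Bernstein argument, it has a perfect matching $F:\mathcal X\to\mathbb Z^n$.

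For each $x\in\mathcal X$ there is then a point $x^*$ with $|x^*-x|\le C$ and $|\Psi(x^*)-F(x)|\le\sqrt n$. Hence

$$|F(x)-F(y)|\le|\Psi(x^*)-\Psi(y^*)|+C,\qquad|x-y|\le|x^*-y^*|+C.$$

In the first inequality, use (5.2) for $\Psi$ with $t=|x-y|+C$. In the second, use (5.2) for $\Psi^{-1}$ with $t=|F(x)-F(y)|+C$. Both nets are uniformly discrete, so the additive constants can be absorbed. For $G=F$ and $G=F^{-1}$ we obtain

$$|G(x)-G(y)|\le C|x-y|\log^\beta\frac R{|x-y|}$$

whenever $x,y\in B_R$ lie in the domain of $G$ and $0<|x-y|<R/2$. Thus $\mathcal X$ is $\omega_\beta$-regular. ∎
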